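\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{hA}{Theorem \ref{thm:main}}
\newtheorem*{hB}{Theorem \ref{thm:least}}
\newtheorem*{hC}{Corollary \ref{cor:criterion}}
\newtheorem*{hD}{Theorem \ref{thm:dichotomy}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aa}{\mathsf{A}}
\newcommand{\Ac}{\mathfrak{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Yb}{\mathcal{Y}_{\boxtimes}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PhiL}{\Phi^{\mathsf{L}}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
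\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Rationality from positivity in Zhu's algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B69 (primary), 18M15, 81R10 (secondary)}
\keywords{vertex algebras, Zhu algebra, rationality, conformal weights, pseudo-traces}

\begin{abstract}
We show that a simple, strongly finitely generated vertex operator algebra $V$ of CFT-type is rational and $C_2$-cofinite as soon as its simple modules other than $V$ are ordinary and have positive conformal weight. Neither semisimplicity of Zhu's algebra nor unitarity is assumed. The main step is that for every simple, self-contragredient, $C_2$-cofinite $V$, rational or not, the least conformal weight is attained by a simple module that is projective.
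\end{abstract}

\maketitle

\section*{Introduction}

The simple modules over a vertex operator algebra (VOA) $V$ correspond to the simple modules over Zhu's algebra $\Aa$ \cite{Zhu}, and can often be listed together with their conformal weights. Deciding whether $V$ is rational is a separate problem, since one must also exclude extensions between these modules. Finiteness of the list is not enough: the triplet algebras are simple and $C_2$-cofinite, yet they are not rational \cite{AM}.

Once rationality is known, it is common to ask in addition that every simple module other than $V$ have positive conformal weight. This condition is used, for instance, in the theory of quantum dimensions \cite{DJX} and in the construction of holomorphic orbifolds \cite{EMS}. Our main result is that it already implies rationality. All VOAs in this paper are of CFT-type.

\begin{hA}
Let $V$ be a simple, strongly finitely generated VOA whose simple admissible modules are either all ordinary or finite in number. If no simple admissible module other than $V$ has conformal weight in $(-\infty,0]$, then $V$ is rational, $C_2$-cofinite, and self-contragredient.
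\end{hA}

In particular, a simple $C_2$-cofinite VOA satisfying the positivity condition is rational.

The closest earlier criteria start from semisimplicity of $\Aa$ or from unitarity. Damiolini, Gibney, and Krashen show that when $\Aa$ is semisimple, $V$ is rational exactly when its mode transition algebras are strongly unital \cite[Theorem 4.0.10]{DGK}. McRae proves that semisimplicity of $\Aa$ suffices if $V$ is simple, self-contragredient, and $C_2$-cofinite \cite{McR}, and Dong, Gao, Ren, and Zhu weaken the last assumption to strong finite generation \cite{DGRZ}. For simple unitary $V$, Dong, Ren, Xu, and Zhu prove that $V$ is rational if and only if the class of the conformal vector is algebraic in $\Aa$ \cite{DRXZ}. They use the Hermitian form both to exclude negative weights and to control the nilpotent part of $\Aa$ at weight zero.

The hypotheses on modules in Theorem \ref{thm:main} involve only the quotient of $\Aa$ by its Jacobson radical. Semisimplicity of $\Aa$ and the existence of strong identity elements become conclusions. They follow from a general property of $C_2$-cofinite VOAs, including the logarithmic ones.

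\begin{hB}
Let $V$ be a simple, self-contragredient, $C_2$-cofinite VOA. Among the simple $V$-modules of least conformal weight, there is one that is projective.
\end{hB}

Thus a non-rational $V$ of this kind has a simple projective module, different from $V$, of weight at most zero. Gainutdinov and Runkel proved that a factorizable finite ribbon category in characteristic zero has a simple projective object \cite{GR2}. The point of Theorem \ref{thm:least} is that one occurs at the bottom of the spectrum. The twist of the category records conformal weights only modulo the integers.

Positivity is not necessary for rationality, but Theorem \ref{thm:least} also yields a criterion that is both necessary and sufficient. It involves only the modules of least weight. We write $\boxtimes$ for the tensor product of $V$-modules and $M^*$ for the dual of $M$.

\begin{hC}
A simple, self-contragredient, $C_2$-cofinite VOA $V$ is rational if and only if $V$ is a direct summand of $M^*\boxtimes M$ for each simple module $M$ of least conformal weight.
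\end{hC}

To avoid assuming $C_2$-cofiniteness in Theorem \ref{thm:main}, we prove the following, building on \cite{DGRZ}.

\begin{hD}
Let $V$ be a simple, strongly finitely generated VOA, all but countably many of whose simple admissible modules are ordinary. Either $V$ is $C_2$-cofinite, or all but countably many complex numbers are conformal weights of simple admissible $V$-modules.
\end{hD}

The idea behind Theorem \ref{thm:least} is to consider a high tensor power of a projective generator. Its character dominates the character of every simple module. On the other hand, the modular $S$-transform of this character involves only simple projective modules. A second application of $S$ turns this comparison of growth rates into a comparison of conformal weights.

The input relating $\boxtimes$ to $S$ is Proposition \ref{prop:verlinde}, a weak form of the non-semisimple Verlinde formula proposed in \cite{CG,GR1}. We prove what is needed by the method of Verlinde and Moore--Seiberg \cite{MS}, which was made rigorous by Huang \cite{Hua08} and adapted to pseudo-traces by McRae \cite{McR}. We claim no originality for that method.

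We do not settle Zhu's conjecture that every rational VOA is $C_2$-cofinite: like \cite{DGRZ}, we assume strong finite generation. We also leave open whether Theorem \ref{thm:main} holds with no assumption that modules be ordinary or finite in number.

\subsection*{Plan of the paper}
Section \ref{sec:background} fixes notation and states the results we take from the literature. In Section \ref{sec:ordinary} we degenerate families of finite-dimensional $\Aa$-modules to prove Theorem \ref{thm:dichotomy}. Theorem \ref{thm:least} is proved in Section \ref{sec:least}, and Theorem \ref{thm:main} and Corollary \ref{cor:criterion} in Section \ref{sec:rational}. Section \ref{sec:algebraic} draws consequences for Zhu algebras and mode transition algebras, and Section \ref{sec:examples} gives examples illustrating the hypotheses.

\section{Zhu's algebra and trace functions}\label{sec:background}

This section collects what we need about Zhu's algebra, tensor products of modules, and genus one correlation functions. We work over $\CC$. By CFT-type we mean that $V=\bigoplus_{n\in\NN}V_n$, with each $V_n$ finite-dimensional and $V_0=\CC\vac$. The conformal vector is $\omega$, the central charge is $c$, and $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$.

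\subsection{Definitions and basic properties}
Admissible modules are the $\NN$-graded ones, and $V$ is \emph{rational} if all of them are completely reducible. Passing to the lowest degree component gives a bijection between simple admissible $V$-modules and simple $\Aa$-modules \cite{Zhu}. As $\Aa$ has countable dimension, the central element $[\omega]$ acts on each simple $\Aa$-module by a scalar. This is the \emph{conformal weight} $h_L$ of the corresponding $V$-module $L$. The module $L$ is \emph{ordinary} if its graded components are finite-dimensional.

Let $R=V/C_2(V)$, where $C_2(V)$ is the span of the vectors $a_{(-2)}b$. This is a graded Poisson algebra, with product induced by $a_{(-1)}b$ and bracket induced by $a_{(0)}b$. The VOA is \emph{$C_2$-cofinite} if $R$ is finite-dimensional, and it is \emph{strongly finitely generated} if and only if $R$ is a finitely generated algebra.

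The images $F_d\Aa$ of the spaces $\bigoplus_{n\le d}V_n$ filter $\Aa$, and $[F_d\Aa,F_e\Aa]\subset F_{d+e-1}\Aa$. There is a natural surjection of graded Poisson algebras \cite[Proposition 3.3]{ALY}
\begin{equation}\label{eq:eta}
R\longrightarrow \gr\Aa .
\end{equation}

\begin{thm}[{\cite[Theorem 1]{DGRZ}}]\label{thm:DGRZ}
Let $V$ be simple and strongly finitely generated.
\begin{enumerate}[label=(\alph*)]
\item If $\Aa$ is finite-dimensional, then $V$ is $C_2$-cofinite.
\item Suppose $[\omega]$ is algebraic in $\Aa$. For each algebra homomorphism $p\colon R\to\CC$, viewed as a functional on $V$, there is $b\in V$ such that $p(L_0a)=p(b_{(0)}a)$ for all $a\in V$.
\end{enumerate}
\end{thm}

\subsection{Strongly finite VOAs}\label{sec:category}

\begin{defn}
A VOA is \emph{strongly finite} if it is simple, $C_2$-cofinite, and isomorphic to its contragredient as a module over itself.
\end{defn}

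For the rest of this section $V$ is strongly finite. Let $\Cc$ be the category of grading-restricted generalized $V$-modules $W=\bigoplus_h W_{[h]}$, where $W_{[h]}$ is a generalized eigenspace of $L_0$. We use the following facts.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Every finitely generated admissible module lies in $\Cc$, and $c$ and all conformal weights are rational numbers \cite{ABD,Miy}. The category $\Cc$ has finitely many simple objects, and its objects have finite length and projective covers \cite{Hua09}.
\item\label{C2} The category $\Cc$ is a braided tensor category with unit $V$ \cite{HLZ,Hua09}. There is an intertwining operator $\Yb$ of type $\binom{X\boxtimes W}{X\ W}$, natural in $X$ and $W$, whose coefficients span $X\boxtimes W$. Each logarithmic intertwining operator of type $\binom{Z}{X\ W}$ equals $\mu\circ\Yb$ for a unique morphism $\mu\colon X\boxtimes W\to Z$.
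\item\label{C3} The category $\Cc$ is a finite tensor category, and in particular it is rigid. This is a recent theorem of McRae, which we use in the form quoted in \cite[\S3]{DRXZ}, where it is cited as [Mc4, Theorem 4.5].
\end{enumerate}

Associativity and unit isomorphisms are suppressed, so that $\Yb$ is the module vertex operator when $X=V$. By \ref{C3}, each $X$ has a dual $X^*$ with morphisms $\ev\colon X^*\boxtimes X\to V$ and $\coev\colon V\to X\boxtimes X^*$ satisfying
\begin{equation}\label{eq:zigzag}
(\id_X\boxtimes\ev)\circ(\coev\boxtimes\id_X)=\id_X .
\end{equation}
Moreover, $\boxtimes$ is exact, the tensor product of a projective object with any object is projective, and projective objects are injective \cite[\S4.2 and \S6.1]{EGNO}.

The operator $\theta=e^{2\pi iL_0}$ and the nilpotent part $N$ of $L_0$ are natural endomorphisms of the identity functor of $\Cc$.

\subsection{Traces and pseudo-traces}\label{sec:traces}
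Let $P_L$ be the projective cover of a simple module $L$, and set
\[
G=\bigoplus_L P_L,\qquad E=\End_V(G),
\]
with one summand for each isomorphism class. Let $e_L\in E$ be the projection onto $P_L$. The exact functor $W\mapsto W_{[h]}$ is represented by a projective object, which must be $\bigoplus_L P_L^{\oplus\dim L_{[h]}}$. Hence, as left $E$-modules,
\begin{equation}\label{eq:Gh}
G_{[h]}\cong\bigoplus_L (Ee_L)^{\oplus \dim L_{[h]}} .
\end{equation}
In particular, $G_{[h]}$ is finitely generated and projective over $E$. Let $\varphi\colon E\to\CC$ be a \emph{symmetric} functional, meaning that $\varphi(ab)=\varphi(ba)$. Composing $\varphi$ with the Hattori--Stallings trace gives the \emph{pseudo-trace} $\Tr^\varphi$ on $\End_E(G_{[h]})$. It vanishes on commutators, and for $f$ in the center of $E$ one has $\Tr^\varphi(fu)=\Tr^{f\varphi}(u)$, where $(f\varphi)(a)=\varphi(fa)$.

Let $\UU$ be the operator implementing the change of coordinate $y\mapsto e^{2\pi iy}-1$ on modules. It is denoted $\UU(1)$ in \cite{Hua05}, and we take $\arg(2\pi i)=\pi/2$. It satisfies $\UU\vac=\vac$ and $\UU L_{-1}=2\pi i(L_{-1}+L_0)\,\UU$. For an intertwining operator $\YY$ and $z\in\CC$, put
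\begin{equation}\label{eq:bracket}
\YY[x;z]=e^{2\pi izL_0}\,\YY(\UU x,1)\,e^{-2\pi izL_0},
\end{equation}
with $\log 1=0$. We regard this as the collection of its components between generalized weight spaces. The formula for $\UU L_{-1}$ gives
\begin{equation}\label{eq:derivative}
\YY[L_{-1}x;0]=2\pi i\,\big[L_0,\YY[x;0]\big].
\end{equation}

Now let $(W,\Tr)$ be either an object of $\Cc$ with the usual trace, or $G$ with a pseudo-trace $\Tr^\varphi$. Let $\mu\colon Z\boxtimes W\to W$ be a morphism, assumed $E$-linear in the second case. For $\tau$ in the upper half-plane and $w\in Z$, define
\[
K_\mu(w,\tau)=\Tr\big(\mu\circ\Yb[w;0]\,e^{2\pi i\tau(L_0-c/24)}\big),
\]
where the trace is summed over the spaces $W_{[h]}$. By \eqref{eq:derivative},
\begin{equation}\label{eq:Kvanish}
K_\mu(L_{-1}w,\tau)=0 .
\end{equation}
If $Z=X_1\boxtimes X_2$, define also
\[
T_\mu(x_1,x_2;z,\tau)=\Tr\big(\mu\circ\Yb[x_1;z]\,\Yb[x_2;0]\,e^{2\pi i\tau(L_0-c/24)}\big).
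\]
This is a double series, indexed by the weights of $W$ and of $X_2\boxtimes W$. By \eqref{eq:bracket}, it is unchanged when the two insertion points are translated together.

For $Z=V$ and $\mu=\id$, we write $F_W$ or $F^\varphi$ in place of $K_\mu$, according to the choice of trace. The character of $W$ is
\[
\ch_W(\tau)=F_W(\vac,\tau)=\sum_h\dim W_{[h]}\,e^{2\pi i\tau(h-c/24)} .
\]

\begin{thm}\label{thm:genusone}
The series $K_\mu$ converge on the upper half-plane, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item For every $W$ in $\Cc$, there is a symmetric functional $\varphi$ on $E$ such that, for all $v\in V$,
\begin{equation}\label{eq:S}
F_W(v,-1/\tau)=F^\varphi(\tau^{L_0}v,\tau).
\end{equation}
\item The series $T_\mu(x_1,x_2;z,\tau)$ converges absolutely to a holomorphic function of $z$ on the strip $-\operatorname{Im}\tau<\operatorname{Im}z<0$. For $z$ in this strip and close to $0$, it has the absolutely convergent expansion
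\[
T_\mu(x_1,x_2;z,\tau)=K_\mu\big(\Yb(x_1,z)x_2,\tau\big),\qquad -\pi<\arg z<0,
\]
in which $K_\mu$ is applied coefficient by coefficient.
\end{enumerate}
\end{thm}

Part (a) combines the modular invariance of genus one conformal blocks \cite{Zhu} with the fact that every such block is a pseudo-trace. The latter goes back to Miyamoto \cite{Miy}, and the form used here is proved in \cite{GZ}. The convergence statements and the genus one associativity in (b) are due to Fiordalisi \cite{Fio}, extending \cite{Hua05}; see also \cite{Hua24}. When \eqref{eq:S} holds, we say that $\varphi$ \emph{represents the $S$-transform of $W$}.

\section{Consequences of having ordinary simple modules}\label{sec:ordinary}

Here we prove Theorem \ref{thm:dichotomy}. Throughout the section $V$ is strongly finitely generated, so $\gr\Aa$ is a finitely generated commutative algebra by \eqref{eq:eta}. The first lemma is an argument of Amitsur \cite{Ami}.

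\begin{lem}\label{lem:amitsur}
Let $x\in\Aa$ be transcendental. Then all but countably many $\lambda\in\CC$ are eigenvalues of $x$ on simple $\Aa$-modules.
\end{lem}

\begin{proof}
If $x-\lambda$ has no left inverse, it lies in a maximal left ideal $I$, and the class of $1$ in $\Aa/I$ is an eigenvector with eigenvalue $\lambda$. Suppose that $x-\lambda$ has a left inverse $y_\lambda$ for uncountably many $\lambda$. Since $\Aa$ has countable dimension, there is a nontrivial relation $\sum_i c_iy_{\lambda_i}=0$ with distinct $\lambda_i$. Multiplying on the right by $\prod_j(x-\lambda_j)$ gives $\sum_ic_i\prod_{j\neq i}(x-\lambda_j)=0$. This is a nonzero polynomial relation for $x$, a contradiction.
\end{proof}

The next lemma lets a family of finite-dimensional modules tend to infinity. Its last step is a trace computation of the kind used by Gabber \cite{Gab}.

\begin{lem}\label{lem:degenerate}
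Suppose that $\Aa$ has infinitely many non-isomorphic simple modules of the same finite dimension $n$. Then there is an algebra homomorphism $p\colon\gr\Aa\to\CC$ that is nonzero in some positive degree and vanishes on all Poisson brackets.
\end{lem}

\begin{proof}
Let $B=\bigoplus_d F_d\Aa\,\hbar^d$ be the Rees algebra, so that $B/\hbar B=\gr\Aa$ and $B/(\hbar-1)B=\Aa$. It is generated by $\hbar$ and finitely many homogeneous elements of positive degree. Consider the affine variety of representations $\rho\colon B\to\Mat_n(\CC)$ for which $\rho(\hbar)$ is a scalar $\eta$. Let $Y$ be the closure of the locus $\eta\neq0$ in this variety.

The group $\mathrm{GL}_n$ acts on $Y$ by conjugation, and $\CC^\times$ acts through the grading of $B$. The quotient $Z=Y/\!\!/\mathrm{GL}_n$ is an affine cone. Its vertex is the image of the representation vanishing in all positive degrees.

Non-isomorphic simple modules have distinct closed orbits, so the fiber $\eta=1$ of $Z$ is infinite. The locus $\eta\ne0$ is the product of this fiber with $\CC^\times$. Thus $Z$ has an irreducible component of dimension at least two. This component contains the vertex, so its intersection with $\eta=0$ has positive dimension. Choose a point of that intersection other than the vertex, and a preimage $\rho_0\in Y$.

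The point $\rho_0$ is a representation of the commutative algebra $\gr\Aa$. It has the same image in $Z$ as its semisimplification. Hence one of its composition factors is a character $p$ that is nonzero in some positive degree. We show that $p$ vanishes on brackets.

By the definition of $Y$, there is a homomorphism $\rho\colon B\to\Mat_n(O)$, where $O=\CC[[s]]$, which reduces to $\rho_0$ and sends $\hbar$ to a nonzero scalar $\eta\in sO$. Choose $y\in B$ such that $\rho_0(y)$ is the projection onto the generalized eigenspace of $p$. By Hensel's lemma, this projection lifts to an idempotent $e\in O[\rho(y)]$. Since $[B,B]\subset\hbar B$, the element $e$ commutes with $\rho(B)$ modulo $\eta$. Therefore $e\rho(a)(1-e)$ and $(1-e)\rho(a)e$ are divisible by $\eta$ for all $a\in B$.

Let $a,b\in B$ be homogeneous and write $[a,b]=\hbar u$. The image of $u$ in $\gr\Aa$ is the bracket $\{\bar a,\bar b\}$ of the images of $a$ and $b$. By the preceding paragraph,
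\[
\eta\,\tr\big(e\rho(u)\big)=\tr\big(e[\rho(a),\rho(b)]e\big)\equiv\tr\big[e\rho(a)e,\,e\rho(b)e\big]=0\pmod{\eta^2}.
\]
Dividing by $\eta$ and setting $s=0$ gives $\operatorname{rank}(e)\,p(\{\bar a,\bar b\})=0$.
\end{proof}

\begin{thm}\label{thm:dichotomy}
Let $V$ be a simple, strongly finitely generated VOA, all but countably many of whose simple admissible modules are ordinary. Either $V$ is $C_2$-cofinite, or all but countably many complex numbers are conformal weights of simple admissible $V$-modules.
\end{thm}

\begin{proof}
If $[\omega]$ is transcendental, the second alternative holds by Lemma \ref{lem:amitsur}. Assume then that $[\omega]$ is algebraic. By Theorem \ref{thm:DGRZ}(a), it suffices to show that $\Aa$ is finite-dimensional.

Suppose not. Then $\gr\Aa$ has a homogeneous element of positive degree that is not nilpotent, and any lift $x\in\Aa$ of this element is transcendental. By Lemma \ref{lem:amitsur}, $x$ has uncountably many eigenvalues on simple $\Aa$-modules. Each simple module has countable dimension and so accounts for only countably many eigenvalues. There are therefore uncountably many simple $\Aa$-modules. All but countably many are finite-dimensional, so infinitely many have the same finite dimension.

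Let $p$ be given by Lemma \ref{lem:degenerate}, and pull it back to $R$ along \eqref{eq:eta}. Then $p(b_{(0)}a)=0$ for all $a,b\in V$. By Theorem \ref{thm:DGRZ}(b), $p(L_0a)=0$ for all $a\in V$. Hence $p$ vanishes in every positive degree, a contradiction.
\end{proof}

\section{Projective modules of least weight}\label{sec:least}

In this section $V$ is strongly finite, and we prove Theorem \ref{thm:least}. We first describe how tensoring with a fixed module affects the $S$-transform.

\subsection{Tensor products and the $S$-transform}

\begin{prop}\label{prop:verlinde}
For each $X$ in $\Cc$, there is a natural endomorphism $f$ of the identity functor of $\Cc$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every $W$, the morphism $f_W$ factors through $X^*\boxtimes X\boxtimes W$.
\item If $\varphi$ represents the $S$-transform of $W$, then $f_G\varphi$ represents the $S$-transform of $X\boxtimes W$.
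\end{enumerate}
\end{prop}

Naturality makes $f_G$ central in $E$, so $f_G\varphi$ is again symmetric.

\begin{proof}
By skew-symmetry of intertwining operators and \ref{C2}, there is a morphism $\beta\colon X\boxtimes X^*\to X^*\boxtimes X$ such that
\begin{equation}\label{eq:skew}
\beta\,\Yb(x,y)x^*=e^{yL_{-1}}\,\Yb(x^*,e^{-\pi i}y)x
\end{equation}
for $x\in X$ and $x^*\in X^*$. For any $W$, define two morphisms $X^*\boxtimes X\boxtimes W\to W$ by
\[
m_W=\ev\boxtimes\id_W,\qquad m'_W=\theta_W\circ m_W\circ\big(\id_{X^*}\boxtimes\theta_{X\boxtimes W}^{-1}\big),
\]
and set
\[
f_W=m'_W\circ\big((\beta\circ\coev)\boxtimes\id_W\big).
\]
All three are natural in $W$. In particular, $m_G$ and $m'_G$ are $E$-linear, and (a) holds.

To prove (b), we compare two holomorphic functions at two corners of a rectangle. Fix $t>0$ and put $\tau=it$ and $\tau'=-1/\tau=i/t$, with $\arg\tau=\pi/2$. Fix homogeneous $x\in X$ and $x^*\in X^*$. We use the pseudo-trace $\Tr^\varphi$ on $G$, and the usual trace on $W$ and $X\boxtimes W$. Define
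\[
g_1(z)=T_{m_W}(x^*,x;z,\tau'),\qquad g_2(z)=T_{m_G}(\tau^{L_0}x^*,\tau^{L_0}x;\tau z,\tau).
\]
By Theorem \ref{thm:genusone}(b), both are holomorphic on
\[
D=\{z\in\CC: -1<\operatorname{Re}z<0,\ \ -1/t<\operatorname{Im}z<0\}.
\]

\smallskip\noindent\emph{The corner $z=0$.}
For $z\in D$ we have $\arg z\in(-\pi,-\pi/2)$, and $\arg(\tau z)=\arg z+\pi/2$ lies in $(-\pi/2,0)$. With these branches,
\[
\Yb(\tau^{L_0}x^*,\tau z)\tau^{L_0}x=\tau^{L_0}\Yb(x^*,z)x .
\]
For small $z\in D$, Theorem \ref{thm:genusone}(b) therefore gives
\[
g_1(z)=F_W\big(\ev\,\Yb(x^*,z)x,\tau'\big),\qquad g_2(z)=F^\varphi\big(\tau^{L_0}\,\ev\,\Yb(x^*,z)x,\tau\big).
\]
These series agree term by term, by \eqref{eq:S}. Hence $g_1=g_2$ on all of $D$.

\smallskip\noindent\emph{The corner $z=-\tau'$.}
Write $z=-\tau'-y$, with $y$ small and $\arg y\in(-\pi/2,0)$. Let $\YY_1=m_W\circ\Yb$, an intertwining operator of type $\binom{W}{X^*\ \,X\boxtimes W}$. We use \eqref{eq:bracket}, and then cyclicity of the trace in each term of the absolutely convergent double series:
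\begin{align*}
g_1(z)&=\Tr_W\big(\YY_1[x^*;-y]\,e^{2\pi i\tau'(L_0-c/24)}\,\Yb[x;0]\big)\\
&=\Tr_{X\boxtimes W}\big(\Yb[x;0]\,\YY_1[x^*;-y]\,e^{2\pi i\tau'(L_0-c/24)}\big).
\end{align*}
By naturality of $\Yb$ and translation invariance, this equals $T_\nu(x,x^*;y,\tau')$, where
\[
\nu=\id_X\boxtimes\ev\boxtimes\id_W\colon X\boxtimes X^*\boxtimes(X\boxtimes W)\longrightarrow X\boxtimes W .
\]
Consequently,
\begin{equation}\label{eq:g1}
g_1(z)=K_\nu\big(\Yb(x,y)x^*,\tau'\big).
\end{equation}

For $g_2$, we have $\tau z=1+\zeta$, where $\zeta=\tau e^{-\pi i}y$ has argument $\arg y-\pi/2\in(-\pi,-\pi/2)$. By \eqref{eq:bracket}, any intertwining operator satisfies $\YY[\,\cdot\,;1+\zeta]=\theta\,\YY[\,\cdot\,;\zeta]\,\theta^{-1}$. Thus
\[
g_2(z)=T_{m'_G}(\tau^{L_0}x^*,\tau^{L_0}x;\zeta,\tau)=K_{m'_G}\big(\tau^{L_0}\Yb(x^*,e^{-\pi i}y)x,\tau\big).
\]
The operator $\tau^{L_0}$ preserves the image of $L_{-1}$, on which $K_{m'_G}$ vanishes by \eqref{eq:Kvanish}. So \eqref{eq:skew} gives
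\begin{equation}\label{eq:g2}
g_2(z)=K_{m'_G}\big(\tau^{L_0}\beta\,\Yb(x,y)x^*,\tau\big).
\end{equation}

\smallskip\noindent\emph{Comparison of coefficients.}
The right sides of \eqref{eq:g1} and \eqref{eq:g2} are absolutely convergent series in the monomials $y^r(\log y)^k$. Here $k$ is bounded, and $r$ runs over a discrete set of rational numbers that is bounded below. Since their sums agree near $0$ in a sector, their coefficients agree. The coefficients of $\Yb(x,y)x^*$ span $X\boxtimes X^*$ as $x$ and $x^*$ vary, so
\[
K_\nu(w,\tau')=K_{m'_G}(\tau^{L_0}\beta w,\tau)\qquad\text{for all }w\in X\boxtimes X^*.
\]
Take $w=\coev(v)$ with $v\in V$. By \eqref{eq:zigzag}, the left side is $F_{X\boxtimes W}(v,-1/\tau)$. By the definition of $f_G$, the right side is $F^{f_G\varphi}(\tau^{L_0}v,\tau)$. This proves the required identity on the positive imaginary axis, and hence on the upper half-plane.
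\end{proof}

\subsection{The least conformal weight}
Let $\Pp$ be the set of isomorphism classes of simple projective objects of $\Cc$. We do not assume that $\Pp$ is nonempty.

\begin{lem}\label{lem:power}
For $n$ sufficiently large, there are constants $c_M$ such that
\[
\ch_{G^{\boxtimes n}}(-1/\tau)=\sum_{M\in\Pp}c_M\ch_M(\tau).
\]
\end{lem}

\begin{proof}
Let $f$ be given by Proposition \ref{prop:verlinde} for $X=G$, and let $L$ be simple. If $f_L\neq0$, then $f_L$ is invertible, so $L$ is a direct summand of the projective module $G^*\boxtimes G\boxtimes L$. Thus $f_L=0$ for $L\notin\Pp$. For such $L$, naturality shows that $f_{P_L}$ maps $P_L$ into the kernel of $P_L\to L$. As $P_L$ is indecomposable of finite length, $f_{P_L}$ is nilpotent. For large $n$, it follows that $f_G^n$ is a linear combination of the idempotents $e_M$ with $M\in\Pp$.

Each $M\in\Pp$ is simple, projective, and injective. So $\Hom(M,P_L)=0=\Hom(P_L,M)$ for $L\not\cong M$, and $\CC e_M$ is a direct factor of $E$. In particular, $F^{e_M\varphi}=\varphi(e_M)F_M$ for every symmetric $\varphi$.

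Let $\varphi$ represent the $S$-transform of $V$. Applying Proposition \ref{prop:verlinde}(b) $n$ times, we find that $f_G^n\varphi$ represents the $S$-transform of $G^{\boxtimes n}$. Now take $v=\vac$ in \eqref{eq:S}.
\end{proof}

The following observation on pseudo-traces is essentially contained in \cite{Miy}.

\begin{lem}\label{lem:pseudo}
For each symmetric $\varphi$, there are polynomials $p_L$ such that $F^\varphi(\vac,\tau)=\sum_Lp_L(\tau)\ch_L(\tau)$, the sum being over the simple modules.
\end{lem}

\begin{proof}
On $G_{[h]}$, the operator $e^{2\pi i\tau L_0}$ acts as $e^{2\pi i\tau h}e^{2\pi i\tau N_G}$, where $N_G$ is a nilpotent central element of $E$. A central element $u$ has pseudo-trace $\varphi(ue_L)$ on $Ee_L$. By \eqref{eq:Gh}, we may take $p_L(\tau)=\varphi(e^{2\pi i\tau N_G}e_L)$.
\end{proof}

\begin{thm}\label{thm:least}
Let $V$ be a simple, self-contragredient, $C_2$-cofinite VOA. Among the simple $V$-modules of least conformal weight, there is one that is projective.
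\end{thm}

\begin{proof}
Since $c$ and the conformal weights are real, the character of a nonzero module is a sum of positive terms on the positive imaginary axis. Fix $n\geq1$ as in Lemma \ref{lem:power}. There is a surjection $G\to V$, and hence a surjection $G^{\boxtimes n}\to G$. So every simple module $L$ is a quotient of $G^{\boxtimes n}$. Lemma \ref{lem:power} then gives a constant $C_1$ such that
\begin{equation}\label{eq:first}
\ch_L(i/t)\le\ch_{G^{\boxtimes n}}(i/t)\le C_1\sum_{M\in\Pp}\ch_M(it)\qquad\text{for all }t>0 .
\end{equation}

Let $W$ be a simple module of least conformal weight, and let $\varphi$ represent its $S$-transform. By \eqref{eq:S} at $\tau=i/t$ and Lemma \ref{lem:pseudo},
\[
\ch_W(it)=F^\varphi(\vac,i/t)=\sum_Lp_L(i/t)\ch_L(i/t).
\]
The numbers $p_L(i/t)$ are bounded for $t\geq1$. Combining this with \eqref{eq:first}, we obtain a constant $C$ such that
\[
0<\ch_W(it)\le C\sum_{M\in\Pp}\ch_M(it)\qquad\text{for all }t\geq1 .
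\]
In particular, $\Pp$ is nonempty. For any simple $L$, the function $\ch_L(it)$ is asymptotic to a positive multiple of $e^{-2\pi t(h_L-c/24)}$ as $t\to\infty$. Hence $h_M\le h_W$ for some $M\in\Pp$.
\end{proof}

\section{Rationality, positivity, and duals}\label{sec:rational}

We now combine Theorems \ref{thm:dichotomy} and \ref{thm:least}. The link with rationality is the following standard fact.

\begin{lem}\label{lem:unit}
If $V$ is strongly finite and projective in $\Cc$, then $V$ is rational.
\end{lem}

\begin{proof}
Every object $W\cong V\boxtimes W$ is projective, so $\Cc$ is semisimple. An admissible module is the sum of its finitely generated graded submodules, which lie in $\Cc$ by \ref{C1}. It is therefore completely reducible.
\end{proof}

\begin{thm}\label{thm:main}
Let $V$ be a simple, strongly finitely generated VOA whose simple admissible modules are either all ordinary or finite in number. If no simple admissible module other than $V$ has conformal weight in $(-\infty,0]$, then $V$ is rational, $C_2$-cofinite, and self-contragredient.
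\end{thm}

\begin{proof}
In either case, all but countably many simple admissible modules are ordinary. No negative real number is a conformal weight, so $V$ is $C_2$-cofinite by Theorem \ref{thm:dichotomy}. The contragredient of $V$ is a simple module of conformal weight $0$, and hence is isomorphic to $V$. Thus $V$ is strongly finite.

Conformal weights are rational by \ref{C1}, so every simple module other than $V$ has positive weight. Hence $V$ is the only simple module of least conformal weight. It is projective by Theorem \ref{thm:least}, and Lemma \ref{lem:unit} applies.
\end{proof}

\begin{cor}\label{cor:criterion}
A simple, self-contragredient, $C_2$-cofinite VOA $V$ is rational if and only if $V$ is a direct summand of $M^*\boxtimes M$ for each simple module $M$ of least conformal weight.
\end{cor}

\begin{proof}
If $V$ is rational, the surjection $\ev\colon M^*\boxtimes M\to V$ splits. Conversely, choose $M$ projective by Theorem \ref{thm:least}. Then $M^*\boxtimes M$ is projective, and so is its direct summand $V$. We conclude by Lemma \ref{lem:unit}.
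\end{proof}

\section{Algebraic consequences}\label{sec:algebraic}

Here we translate our results into statements about $\Aa$, the higher level Zhu algebras $\Aa_d$, and the mode transition algebras $\Ac_d$ of \cite{DGKsm}. We write $\PhiL(\mathsf{M})$ for the generalized Verma module induced from an $\Aa$-module $\mathsf{M}$. It is generated by its degree zero component, which is $\mathsf{M}$.

The criterion of \cite[Theorem 4.0.10]{DGK} requires $\Aa$ to be semisimple and every simple $\Aa$-module to induce a simple ordinary $V$-module. For one block of least weight, both requirements hold automatically.

\begin{cor}\label{cor:block}
Let $V$ be strongly finite. There is a simple $\Aa$-module $\mathsf{S}$, on which $[\omega]$ acts by the least conformal weight, such that $\End_\CC(\mathsf{S})$ is a direct factor of the algebra $\Aa$, and $\PhiL(\mathsf{S})$ is simple and ordinary.
\end{cor}

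\begin{proof}
Let $M$ be as in Theorem \ref{thm:least}, with lowest weight space $\mathsf{S}$. Let $\mathsf{M}$ be an indecomposable finite-dimensional $\Aa$-module, with submodules $\mathsf{M}_2\subset\mathsf{M}_1$ such that $\mathsf{M}_1/\mathsf{M}_2\cong\mathsf{S}$. The submodule of $\PhiL(\mathsf{M})$ generated by $\mathsf{M}_j$ has degree zero component $\mathsf{M}_j$. Hence $M$ is a composition factor of $\PhiL(\mathsf{M})$. Being projective and injective, it is a direct summand.

The element $[\omega]$ has a single eigenvalue on $\mathsf{M}$, so the grading of $\PhiL(\mathsf{M})$ is its grading by generalized $L_0$-eigenspaces. Every direct summand is therefore graded and generated in degree zero. As $\mathsf{M}$ is indecomposable, so is $\PhiL(\mathsf{M})$. We conclude that $\PhiL(\mathsf{M})=M$ and $\mathsf{M}=\mathsf{S}$. Thus $\mathsf{S}$ is the only indecomposable module in its block of the finite-dimensional algebra $\Aa$, and this block is $\End_\CC(\mathsf{S})$.
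\end{proof}

\begin{cor}\label{cor:higher}
Let $V$ satisfy the hypotheses of Theorem \ref{thm:main}. Then $\Aa$ is semisimple, every $\Ac_d$ is strongly unital, and
\[
\Aa_d\cong\prod_{j=0}^d\ \prod_L\End_\CC\big(L_{[h_L+j]}\big),
\]
where $L$ runs over the simple $V$-modules. The sheaves of coinvariants of simple $V$-modules are vector bundles on the moduli stacks $\overline{\mathcal{M}}_{g,n}$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $V$ is rational and $C_2$-cofinite. The algebraic statements follow from \cite{Zhu} and \cite[Theorem 4.0.10 and Corollary 5.0.1]{DGK}, and the last statement from \cite{DGT}.
\end{proof}

\section{Examples}\label{sec:examples}

The following examples illustrate Theorem \ref{thm:least} and the hypotheses of Theorem \ref{thm:main}.

\subsection{Triplet VOAs}
For $p\geq2$, the triplet algebra $\mathcal{W}(p)$ is strongly finite and not rational \cite{AM}. Its $2p$ simple modules have conformal weights
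\[
h_{r,s}=\frac{(pr-s)^2-(p-1)^2}{4p},\qquad r\in\{1,2\},\quad 1\le s\le p,
\]
and the projective ones are those with $s=p$ \cite{NT}. The least weight is $h_{1,p}=-(p-1)^2/4p$, in agreement with Theorem \ref{thm:least}. For $p=2$ the weights are $0$, $-1/8$, $1$, and $3/8$. So Theorem \ref{thm:main} fails if even one simple module is allowed to have negative weight.

\subsection{Virasoro VOAs}
The simple Virasoro VOA of central charge $-22/5$ is rational, and its conformal weights are $0$ and $-1/5$. It falls under Corollary \ref{cor:criterion} but not under Theorem \ref{thm:main}. For generic central charge, all simple admissible modules are ordinary and every complex number is a conformal weight. This is the second alternative of Theorem \ref{thm:dichotomy}.

\subsection{A square-zero extension}
Let $U$ be the simple affine VOA of $\mathfrak{sl}_2$ at level $4$, and let $J$ be its simple module of conformal weight $1$. Give $V=U\oplus J$ the VOA structure in which all products of two elements of $J$ vanish. Then $V$ is $C_2$-cofinite and of CFT-type. The square-zero ideal $J$ acts trivially on simple modules, so these are the five simple $U$-modules, of weights $0$, $1/8$, $1/3$, $5/8$, and $1$.

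The surjection $V\to U$ of $V$-modules does not split, since $V$ is generated by its weight zero space. Thus $V$ is not rational, and its only simple module of least weight is not projective. Simplicity of $V$ cannot be replaced by the requirement that there be just one simple module of non-positive weight.

\end{document}
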